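\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\Alb}{{\rm Alb}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\pf}{{\rm perf}}
\newcommand{\ov}{\overline}

\begin{document}
\title[Affine varieties and abelian $L$-functions]{Affine varieties over finite
fields and their abelian $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
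We show that a normal affine variety of dimension at least two over a finite
field is determined, up to perfection, by the $L$-functions of its abelian
{\'e}tale covers. More precisely, every isomorphism of character groups which
preserves $L$-functions is geometric. As a consequence, we obtain the
isomorphism form of Grothendieck's anabelian conjecture for all smooth affine
varieties of dimension at least two over finite fields.
\end{abstract}

\maketitle

\section{Introduction}
Class field theory attaches to a variety over a finite field an abelian
profinite group, together with one Frobenius element for each closed point.
The inverse problem asks whether the variety can be recovered from these data
or, what is the same, from its abelian $L$-functions.

Fix a prime $p$. In this paper, an {\sl affine variety} is a normal integral
affine scheme of finite type over $\F_p$. For an affine variety $X$, let
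$\Pi_X$ be the maximal abelian pro-$p$ quotient of $\pi_1(X)$. Let $\Pi^\vee_X$
be the group of its continuous complex characters, and let $[x] \in \Pi_X$ be
the Frobenius element of a closed point $x \in |X|$. For $\chi \in \Pi^\vee_X$,
set
\[
L(X, \chi, s) = \prod_{x \in |X|} \big(1 - \chi([x])\, |k(x)|^{-s}\big)^{-1}.
\]

For global fields, the inverse problem was solved by Cornelissen, de Smit, Li,
Marcolli and Smit.

\begin{thm}[\cite{CSLMS}]\label{thm:global}
Two global fields are isomorphic if and only if there is an isomorphism between
their groups of Dirichlet characters which preserves $L$-series.
\end{thm}

Booher and Voloch \cite{BV} recover curves from smaller families of characters,
taken over all extensions of the constant field. They rely on Zilber's solution
\cite{Zilber} of a conjecture of Bogomolov, Korotiaev and Tschinkel \cite{BKT}.
Castle and Hasson \cite{CH} have extended Zilber's theorem to certain
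subvarieties of abelian varieties. These methods need an embedding into a
semi-abelian variety, and say nothing about $\A^2$.

\subsection{Main results}
Let $F$ denote the absolute Frobenius and let $X_\pf = \varprojlim_F X$ be the
perfection of $X$. Passing to $X_\pf$ changes neither the fundamental group nor
the closed points. So $X_\pf$ is the most that one can hope to recover.

\begin{thm}\label{thm:main}
Let $X$ and $Y$ be affine varieties with $\dim(X) \ge 2$. Let
$\theta: \Pi^\vee_Y \to \Pi^\vee_X$ be a group isomorphism such that
\[
L(X, \theta(\chi), s) = L(Y, \chi, s) \quad \mbox{for all } \chi \in \Pi^\vee_Y.
\]
Then there is an isomorphism of schemes $\phi: X_\pf \to Y_\pf$ such that
$\theta = \phi^*$. It is unique up to a power of $F$.
\end{thm}

The theorem uses only characters of $p$-power order on $X$ itself. No open
subsets, covers or extensions of the constant field occur in its hypothesis.
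As far as we know, it is new even for $X = Y = \A^2$. It has the following
reformulation in terms of 0-cycles.

\begin{cor}\label{cor:cycles}
Let $X$ and $Y$ be as above and let $\psi: |X| \to |Y|$ be a bijection which
preserves the orders of the residue fields. Then $\psi$ is induced by an
isomorphism $X_\pf \simeq Y_\pf$ if and only if it extends, through the
reciprocity maps, to a topological isomorphism
$\pi^{\rm ab}_1(X) \simeq \pi^{\rm ab}_1(Y)$.
\end{cor}

\subsection{Anabelian geometry}
Grothendieck \cite{Gro} predicted that every point of a smooth variety has a
basis of {\sl anabelian} neighborhoods, that is, of neighborhoods which are
determined by their fundamental groups. Schmidt and Stix \cite{SS} proved this
over finitely generated fields of characteristic zero, using special Artin
neighborhoods. Over finite fields, the anabelian property is known for affine
curves by Tamagawa \cite{Tam}, for proper hyperbolic curves by Mochizuki
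\cite{Moc}, and for function fields by Uchida \cite{Uch} and Pop (see
\cite{Sza}). We deduce from Theorem~\ref{thm:main} that over a finite field
{\sl every} smooth affine neighborhood is anabelian.

\begin{thm}\label{thm:anab}
Let $X$ and $Y$ be smooth affine varieties with $\dim(X) \ge 2$. Let
$\gamma: \pi_1(X) \to \pi_1(Y)$ be an isomorphism of profinite groups which
commutes with the projections to $\Gal(\ov{\F}_p/\F_p)$. Then $\gamma$ is induced,
up to an inner automorphism, by an isomorphism $X_\pf \to Y_\pf$. This
isomorphism is unique up to a power of $F$.
\end{thm}

The deduction uses Achinger's theorem \cite{Ach} that connected affine
$\F_p$-schemes are $K(\pi,1)$. It also uses Tamagawa's idea of counting points
from the fundamental group by the trace formula.

\subsection{Outline}
We transport functions from $Y$ to $X$ one at a time. Let $f$ be a general
function on $Y$. In \S~\ref{sec:pencil}, we show that $\theta$ takes the
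characters which come from $f$ to characters which come from a pencil on $X$.
The argument is modeled on the theorem of Castelnuovo and de Franchis, in which
the vanishing of cup products produces a pencil (see \cite{Cat}). Cup products
are not part of our data. We force them to vanish by choosing covers for which
their Frobenius eigenvalues have too many Galois conjugates to occur in the
zeta function. In \S~\ref{sec:base}, we identify the base of the pencil with the
affine line, and this gives a function on $X$. In \S~\ref{sec:final}, we assemble
these functions into a ring homomorphism with the help of two lemmas from
\S~\ref{sec:prelim}.

\section{0-cycles and $L$-functions}\label{sec:prelim}
In this section, we translate the hypothesis of Theorem~\ref{thm:main} into a
statement about closed points. We then prove a Bertini lemma and a rigidity
lemma.

We fix a prime $\ell \neq p$ and embeddings of $\ov{\Q}$ into $\C$ and
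$\ov{\Q}_\ell$. For a finite field $k$, we let $k_n$ be its extension of degree
$n$. The cohomology of a $k$-scheme is taken over $\ov{k}$, with coefficients
in $\ov{\Q}_\ell$ unless a sheaf is specified. We use Deligne's theory of weights
\cite{Del} freely.

\subsection{Frobenius elements}
The elements $[x]$ define the reciprocity map $\sZ_0(X) \to \Pi_X$ on the group
of 0-cycles. It commutes with push-forward, and its image is dense by the
Chebotarev theorem. A function $g \in \sO(X)$ defines the Artin-Schreier
character
\[
\chi_g([x]) = \zeta^{\Tr_{k(x)/\F_p} g(x)}, \qquad \zeta = e^{2\pi i/p}.
\]

\begin{lem}\label{lem:indep}
For an affine variety $X$, the map $\sZ_0(X) \to \Pi_X$ is injective. The
characters $\chi_g$ separate the elements of $\sZ_0(X)/p$.
\end{lem}
\begin{proof}
A Witt vector $w \in W_r(\sO(X))$ defines, by Artin-Schreier-Witt theory, a map
$\Pi_X \to \Z/p^r$ which takes $[x]$ to the trace of $w(x)$. The trace
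$W_r(k(x)) \to \Z/p^r$ is surjective. By the Chinese remainder theorem, one can
prescribe $w(x)$ at finitely many closed points. So these maps separate the
elements of $\sZ_0(X)/p^r$ for every $r \ge 1$.
\end{proof}

Suppose that $X$ is a scheme over a finite field $k$. A point $x \in X(k_n)$
gives, by push-forward, a 0-cycle $[x]$ of degree $n$. We set
\[
\mu^X_n = \sum_{x \in X(k_n)} \delta_{[x]} \quad \mbox{and} \quad
S_n(X, \chi) = \sum_{x \in X(k_n)} \chi([x]).
\]
Thus $S_n(X, -)$ is the Fourier transform of the measure $\mu^X_n$ on $\Pi_X$.

\begin{lem}\label{lem:points}
Let $X$ and $Y$ be affine varieties over $k$ and let $\gamma: \Pi_X \to \Pi_Y$ be a
continuous homomorphism. The following are equivalent.
\begin{enumerate}
\item $L(X, \chi \circ \gamma, s) = L(Y, \chi, s)$ for all $\chi \in \Pi^\vee_Y$.
\item $\gamma_*\mu^X_n = \mu^Y_n$ for all $n \ge 1$.
\item There is a degree preserving bijection $\psi: |X| \to |Y|$ such that
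$\gamma([x]) = [\psi(x)]$ for all $x$.
\end{enumerate}
\end{lem}
\begin{proof}
The sums $S_n$ and the $L$-function determine each other, so (1) and (2) are
equivalent by Fourier inversion. Clearly (3) implies (2). Assume (2), and
suppose that $\psi$ has been defined on the points of degree less than $n$.
Subtracting their contribution from $\mu_n$ gives
$\sum_{\deg x = n} \delta_{\gamma([x])} = \sum_{\deg y = n} \delta_{[y]}$.
The elements $[y]$ are distinct by Lemma~\ref{lem:indep}. This defines $\psi$ in
degree $n$.
\end{proof}

\begin{exm}\label{exm:sharp}
The plane and the normal surface $xy = z^p$ have isomorphic perfections. So one
cannot replace $X_\pf$ by $X$ in Theorem~\ref{thm:main}. Nor can one drop the
assumption that the varieties are affine. Indeed, $\P^1 \times \P^1$ and the
blow-up of $\P^2$ at a rational point are geometrically simply connected and
have the same zeta function. Their perfections differ, because only the second
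surface has a curve of negative self-intersection.
\end{exm}

\subsection{Primitive functions}
Let $Y$ be an affine variety and let $k$ be the algebraic closure of $\F_p$ in
its function field. Then $k \subset \sO(Y)$, and $Y$ is geometrically integral
over $k$. We call $f \in \sO(Y) \setminus k$ {\sl primitive} if $k(f)$ is
algebraically closed in $k(Y)$. The generic fiber of $f: Y \to \A^1_k$ is then
geometrically irreducible. In particular, a geometrically non-trivial character
of $\A^1_k$ remains so on $Y$.

\begin{lem}\label{lem:Bertini}
Assume that $d = \dim(Y) \ge 2$ and let $g_1, \dots, g_m \in \sO(Y)$. There are
infinitely many $w \in \sO(Y)$ such that all $w + g_i$ are primitive. In
particular, every function is a difference of two primitive ones.
\end{lem}
\begin{proof}
Choose a normal projective variety $\ov{Y} \subset \P^N_k$ and a linear form $h$
with $Y = \ov{Y} \cap \{h \neq 0\}$. Let $T_n$ be the set of forms $u$ of degree $n$
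such that $\ov{Y} \cap \{u = 0\}$ is geometrically irreducible, and is smooth of
dimension $d-1$ at some point.

We claim that the proportion of $T_n$ among all forms of degree $n$ tends to
one. For the first condition, this is the Bertini irreducibility theorem of
Charles and Poonen \cite[Theorem~1.1]{CP}. For the second, let $y$ be a smooth
closed point with residue field of order $Q$. For large $n$, the section passes
through $y$ and is smooth there with probability $Q^{-1}(1 - Q^{-d})$. Finitely
many of these events are independent when $n$ is large, and the sum of their
probabilities over all $y$ diverges. This proves the claim.

Let $u \in T_n$ with $n \ge 2$ and set $f = u/h^n$. The divisor of $u$ on
$\ov{Y}_{\ov{k}}$ is a prime divisor with multiplicity one. Its degree prevents
it from lying in $\{h = 0\}$, so it is the divisor of zeros of $f$. Let $B$ be the
smooth projective curve whose function field is the algebraic closure of $k(f)$
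in $k(Y)$. Every $b \in B(\ov{k})$ is the image of the generic point of a prime
divisor of $\ov{Y}_{\ov{k}}$, as one sees by pulling back a function whose only
zero is $b$. Hence $f$ has a single simple zero on $B_{\ov{k}}$, and so $f$ is
primitive.

For large $n$, each $g_ih^n$ is given by a form of degree $n$. The proportion of
the forms $u$ with $u + g_ih^n \in T_n$ for all $i$ tends to one. The functions
$w = u/h^n$ have the required property.
\end{proof}

\subsection{Removing variable powers of Frobenius}

\begin{lem}\label{lem:rigid}
Let $X$ be an affine variety of dimension $d \ge 1$. Let $u_i: X \to Z_i$,
$1 \le i \le m$, be morphisms to affine schemes of finite type over $\F_p$. Let
$V \subset \prod_i Z_i$ be a closed subscheme. Suppose that for every
$x \in X(\ov{\F}_p)$ there are integers $e_i(x)$ with
$(F^{e_i(x)}u_i(x))_i \in V(\ov{\F}_p)$. Then there are integers $e_i \ge 0$ such
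that $(F^{e_i} \circ u_i)_i$ maps $X$ into $V$.

In particular, if $u_1, u_2: X \to Z$ induce the same map $|X| \to |Z|$, then
$F^{e_1} \circ u_1 = F^{e_2} \circ u_2$ for some $e_1, e_2 \ge 0$.
\end{lem}
\begin{proof}
Embed $X$ and the $Z_i$ in affine spaces and fix finitely many equations for
$V$. By the Lang-Weil estimate, there are arbitrarily large $\nu$ with
$|X(\F_{p^\nu})| \ge p^{\nu d}/2$. For $x \in X(\F_{p^\nu})$, the integers $e_i(x)$
matter only modulo $\nu$. We may also add a common integer to them, because $V$
is defined over $\F_p$. Any $m$ residues modulo $\nu$ leave a cyclic gap of
length at least $\nu/m$. We can therefore assume that
$0 \le e_i(x) \le \nu - \nu/m$.

Some tuple $(e_i)$ occurs for at least $p^{\nu d}/(2\nu^m)$ points. Pull back an
equation of $V$ by $(F^{e_i} \circ u_i)_i$. The result is a polynomial of degree
$O(p^{\nu - \nu/m})$ which vanishes at all these points. If it is not zero on $X$,
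then B{\'e}zout's theorem bounds the number of its zeros in $X(\F_{p^\nu})$ by
$O(p^{\nu d - \nu/m})$. This is impossible for large $\nu$. For the last
assertion, take $V$ to be the diagonal.
\end{proof}

\section{Construction of a pencil}\label{sec:pencil}
Until the end of \S~\ref{sec:proof-main}, we let $X$, $Y$ and $\theta$ be as in
Theorem~\ref{thm:main}. Let $\gamma: \Pi_X \to \Pi_Y$ be dual to $\theta$, and let
$\psi: |X| \to |Y|$ be the bijection given by Lemma~\ref{lem:points} over $\F_p$.
Since $X$ and $Y$ have the same zeta function, they have the same dimension
$d \ge 2$, and their constant fields have the same order $q$. We identify both
constant fields with a field $k$, and we write $\A^1$ for ${\rm Spec}\, k[t]$.

We fix a primitive function $f \in \sO(Y)$. The goal of this section is the
following.

\begin{prop}\label{prop:pencil}
There are a dense open subset $X^\circ \subset X$, a smooth affine curve $B$ over
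$k$, a smooth surjection $\pi: X^\circ \to B$ with geometrically irreducible
fibers, and a continuous homomorphism $\rho: \Pi_B \to \Pi_{\A^1}$ such that
$\rho \circ \pi_* = f_* \circ \gamma$ on $\pi_1(X^\circ)$.
\end{prop}

\subsection{Eigenvalues of weight one and two}
Let $U$ be a smooth geometrically connected $k$-scheme of finite type. There is
a morphism $U \to \Alb(U)$ to an abelian variety over $k$ which is universal up
to translation. It identifies $H^1(\Alb(U))$ with the part of weight one in
$H^1(U)$. The other Frobenius eigenvalues on $H^1(U)$ are $q$ times roots of
unity. These standard facts reduce to the case of an open subset of a smooth
projective variety by an alteration \cite{dJ} and the trace map.

Let $V$ be a geometrically integral $k$-scheme of finite type and of dimension
$d$. We define integers $m_V(\alpha)$, almost all zero, by
\[
q^{-nd}\, |V(k_n)| = \sum_{\alpha \in \ov{\Q}^\times} m_V(\alpha)\, \alpha^{-n}
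\qquad (n \ge 1).
\]
The function $m_V$ depends only on the zeta function of $V$, and it is invariant
under $\Gal(\ov{\Q}/\Q)$.

\begin{lem}\label{lem:weights}
Let $U \subset V$ be the smooth locus.
\begin{enumerate}
\item If $\alpha$ has weight one, then its multiplicity on $H^1(U)$ is
$-m_V(\alpha)$.
\item If $\alpha$ has weight two and $\alpha/q$ is not a root of unity, then its
multiplicity on $H^2(U)$ is $m_V(\alpha)$.
\end{enumerate}
\end{lem}
\begin{proof}
By the trace formula and Poincar{\'e} duality, $m_U(\alpha)$ is the alternating
sum of the multiplicities of $\alpha$ on the groups $H^i(U)$. The weights of
$H^i(U)$ are at least $i$. Since $\dim(V \setminus U) < d$, the difference
$m_V - m_U$ is supported on numbers of weight at least three and on numbers which
are $q$ times a root of unity. Both assertions now follow from the description
of $H^1(U)$ above.
\end{proof}

\subsection{Gauss sums}
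We write the torsion-free Galois module $W = \ov{\Q}^\times \otimes \Q$
multiplicatively. Fix $c \in k$ with $\Tr_{k/\F_p}(c) = 1$. For a prime number
$a$, set $M_a = p^a - 1$ and let $C_a$ be the curve $z^p - z = c\,t^{M_a}$ over $k$.

Let $\omega$ be the Teichm{\"u}ller character of $\F_{p^a}$ for some prime of
$\ov{\Q}$ above $p$. For $u \in (\Z/M_a)^\times$, let $g(\omega^{-u}) \in W$ be the
class of the Gauss sum. It does not depend on the additive character. We set
\[
O_a = \{\, g(\omega^{-u})^{[k:\F_p]/a} \mid u \in (\Z/M_a)^\times \,\} \subset W.
\]
This is a single Galois orbit, on which $\Gal(\ov{\Q}/\Q)$ acts through
$(\Z/M_a)^\times$. By Davenport and Hasse \cite{DH}, every element of $O_a$ is the
class of a Frobenius eigenvalue on $H^1(C_a)$.

\begin{lem}\label{lem:Gauss}
Let $a \neq b$ be primes, $\alpha \in O_a$ and $\beta \in O_b$. The Galois orbit of
$\alpha\beta$ in $W$ has at least $\varphi(M_a)\varphi(M_b)/(p^2ab)$ elements, where
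$\varphi$ is Euler's function.
\end{lem}
\begin{proof}
By Stickelberger's theorem, the valuation of $g(\omega^{-u})$ for $0 < u < M_a$ is
proportional to the sum of the $p$-adic digits of $u$. This sum is one only when
$u$ is a power of $p$. So the stabilizer of $\alpha$ in $(\Z/M_a)^\times$ has order
at most $a$, and similarly for $\beta$.

Let $H_a \subset (\Z/M_a)^\times$ consist of the classes which are $1$ modulo
$p-1$. Since $\gcd(M_a, M_b) = p-1$, the product $H_a \times H_b$ is a subgroup of
$\Gal(\Q(\mu_{M_a}, \mu_{M_b})/\Q)$. Its order is at least
$\varphi(M_a)\varphi(M_b)/p^2$. Suppose that $(u,v) \in H_a \times H_b$ fixes
$\alpha\beta$. Then $\delta = u(\alpha)/\alpha = \beta/v(\beta)$ is fixed by $(u,1)$.
Hence $u^j(\alpha) = \delta^j\alpha$ for all $j$. As $u$ has finite order and $W$
is torsion-free, we get $\delta = 1$. So the stabilizer of $\alpha\beta$ in
$H_a \times H_b$ has order at most $ab$.
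\end{proof}

\subsection{Proof of Proposition~\ref{prop:pencil}}
Set $K = k(X)$. For $R \in k[t]$, let $\sL_R$ be the Artin-Schreier sheaf on
$\A^1$. There is a constant $C$, depending only on $Y$ and $f$, such that
\begin{equation}\label{eqn:Betti}
\sum_i \dim H^i_c(Y, f^*\sL_R) \le CN \quad \mbox{whenever } N \ge 1 \mbox{ and }
\deg(R) < N.
\end{equation}
This follows from the Leray spectral sequence and the
Grothendieck-Ogg-Shafarevich formula for the sheaves
$R^jf_!\ov{\Q}_\ell \otimes \sL_R$. Since $\varphi(M) \ge M/(1 + \log_2 M)$, we can
choose $a_0$ such that
\begin{equation}\label{eqn:a0}
\varphi(M_a)\varphi(M_b)/(p^2ab) > Cp^{b+2} + 1
\quad \mbox{whenever } a \ge a_0 \mbox{ and } 2a < b \le 8a.
\end{equation}

We call a pair $(G,a)$ {\sl admissible} if $a \ge a_0$ is prime and $G \in k[t]$ has
degree prime to $p$ and at most $p^a$. Let $\chi_{G,a} \in \Pi^\vee_Y$ be the
character of the function $c\,G(f)^{M_a}$. Let $Y_{G,a} \to Y$ and $X_{G,a} \to X$ be
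the covers of degree $p$ defined by $\chi_{G,a}$ and $\theta(\chi_{G,a})$. We
write $\sigma$ for a generator of either Galois group.

The polynomial $cG^{M_a}$ has degree prime to $p$, and $f$ is primitive. So
$Y_{G,a}$ is geometrically integral. The scheme $X_{G,a}$ is normal and has the
same zeta function, so it is geometrically integral too.

\vskip .2cm

{\sl Step 1: Abelian varieties.}
There is a dominant $\sigma$-equivariant map $Y_{G,a} \to C_a$, and
$H^1(C_a)^\sigma = 0$. Hence every element of $O_a$ is the class of an eigenvalue
on $H^1(Y^{\rm sm}_{G,a})/H^1(Y^{\rm sm})$. By Lemma~\ref{lem:weights}(1), the same is
true for $H^1(X^{\rm sm}_{G,a})/H^1(X^{\rm sm})$.

Choose $P \in \Z[T]$ whose roots are those Frobenius eigenvalues of
$\Alb(X^{\rm sm}_{G,a})$ whose classes are not in $O_a$. Let $A_{G,a}$ be the image
of the endomorphism $P({\rm Frob})(\sigma - 1)$ of this abelian variety. We obtain
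a morphism
\[
j_{G,a}: X^{\rm sm}_{G,a} \to A_{G,a}
\]
which is injective on $H^1$ and commutes with $\sigma$ up to a translation. The
space $H^1(A_{G,a})$ is non-zero and has no $\sigma$-invariants. All its Frobenius
eigenvalues have their classes in $O_a$.

Let $E_{G,a} \subset k(X_{G,a}) \subset \ov{K}$ be the function field of the image of
$j_{G,a}$. It follows from these properties that $E_{G,a}$ is transcendental over
$k$, and that $\sigma$ preserves it and acts on it non-trivially.

\vskip .2cm

{\sl Step 2: Vanishing of cup products.}
Let $(G,a)$ be admissible and let $b$ be a prime with $2a < b \le 8a$. Set
\[
A = A_{G,a}, \quad A' = A_{t,b}, \quad X' = X_{G,a} \times_X X_{t,b}, \quad
Y' = Y_{G,a} \times_Y Y_{t,b}.
\]
We have $\deg(G^{M_a}) < M_b$. So every non-trivial $\F_p$-linear combination of
$cG^{M_a}$ and $ct^{M_b}$ has degree prime to $p$ and less than $p^b$. Hence $Y'$ is
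geometrically integral. The zeta functions of $X'$ and $Y'$ are products of the
same $p^2$ $L$-functions. Thus $X'$ is geometrically integral as well, and the
support of $m_{X'}$ has at most $Cp^{b+2}$ elements by \eqref{eqn:Betti}.

Let $\alpha$ and $\beta$ be Frobenius eigenvalues on $H^1(A)$ and $H^1(A')$. By
Lemma~\ref{lem:Gauss} and \eqref{eqn:a0}, we have $m_{X'}(\alpha\beta) = 0$, and
$\alpha\beta/q$ is not a root of unity. Lemma~\ref{lem:weights}(2) shows that
$\alpha\beta$ is not an eigenvalue on $H^2(X'^{\rm sm})$. Therefore the cup product
\[
H^1(A) \otimes H^1(A') \to H^2(X'^{\rm sm})
\]
is zero.

\vskip .2cm

{\sl Step 3: The Hodge index theorem.}
By \cite{dJ}, there is a smooth projective geometrically connected variety $Z$
over a finite extension of $k$, with a dense open subset $Z^\circ$ and a dominant
generically finite map $Z^\circ \to X'^{\rm sm}$. The maps from $Z^\circ$ to $A$ and
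$A'$ extend to $Z$. The kernel of $H^2(Z) \to H^2(Z^\circ)$ is spanned by classes of
divisors. Since no $\alpha\beta/q$ is a root of unity, Step~2 implies that
$H^1(A) \otimes H^1(A') \to H^2(Z)$ is zero.

Let $D$ and $D'$ be the pull-backs to $Z$ of ample classes on $A$ and $A'$, and let
$H$ be ample on $Z$. The class of $D$ comes from $\wedge^2H^1(A)$ and that of $D'$
from $\wedge^2H^1(A')$. Hence $D \cdot D' \cdot H^{d-2} = 0$. Both $D$ and $D'$ are
nef, and both have positive intersection with $H^{d-1}$. The Hodge index theorem
on a surface section of $Z$ now gives $(D + D')^2 \cdot H^{d-2} = 0$. So the image
of $Z$ in $A \times A'$ is a curve.

We conclude that $E_{G,a}$ and $E_{t,b}$ have transcendence degree one and have
the same algebraic closure in $\ov{K}$. If $a_0 \le a < a'$ are consecutive primes,
then $a' < 2a$, and a prime $b$ between $4a$ and $8a$ serves for both $a$ and $a'$.
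So this algebraic closure $\ov{E}$ is the same for all admissible pairs.

Set $E = \ov{E} \cap K$. It contains the fields $E^\sigma_{G,a}$, so it is a
function field in one variable which is algebraically closed in $K$. By Step~1,
the field $k(X_{G,a})$ is the compositum of $K$ and the cyclic extension $E_{G,a}$
of $E^\sigma_{G,a}$. Hence every $\theta(\chi_{G,a})$ comes from a character of the
absolute Galois group of $E$.

\vskip .2cm

{\sl Step 4: The remaining characters.}
Since $k$ is perfect, the extension $K/E$ is regular by MacLane's theorem (see
\cite[Lemma~7.2]{Bad}). So it has a model $\pi: X^\circ \to B$ which is smooth and
surjective with geometrically irreducible fibers. For any such model, the
sequence
\begin{equation}\label{eqn:homotopy}
\pi_1(X^\circ_{\ov{E}}) \to \pi_1(X^\circ) \to \pi_1(B) \to 1
\end{equation}
is exact \cite[Lemma~2]{KL}. It therefore suffices to show that
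$\chi = \theta(f^*\eta)$ is trivial on $X^\circ_{\ov{E}}$ for every
$\eta \in \Pi^\vee_{\A^1}$.

Suppose that it is not. Then $\chi$ is geometrically non-trivial on all but
finitely many fibers of $\pi$. By the Lang-Weil estimates, we can find $n$ prime to
$p$ and points $x, x' \in X^\circ(k_n)$ with $\pi(x) = \pi(x')$ and
$\chi([x]) \neq \chi([x'])$. Extending $\psi$ linearly, we can write
\[
f_*\psi([x]) = e[v], \qquad f_*\psi([x']) = e'[v'],
\]
where $v, v' \in |\A^1|$ and $e\deg(v) = e'\deg(v') = n$. Since $\eta$ takes
different values on these cycles, we have $v \neq v'$.

Choose $G \in k[t]$ of degree prime to $p$ with $G(v) = 0$ and $G(v') = 1$, and
choose $a$ so that $(G,a)$ is admissible. Then $\theta(\chi_{G,a})$ takes the value
$1$ on $[x]$ and the value $\zeta^n \neq 1$ on $[x']$. But this character comes
from $B$, by Step~3 and \eqref{eqn:homotopy}. This contradiction proves the
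proposition. \qed

\section{The base of the pencil}\label{sec:base}
In this section, we show that the pencil of Proposition~\ref{prop:pencil} is given
by a regular function on $X$ which takes the same values as $f$.

\subsection{The affine line}
We recall the class field theory of $\A^1$ (see \cite{Serre}). Set
$\Gamma_j = 1 + T^jk[[T]]$ for $j \ge 1$, and $\Gamma = \Gamma_1$. The group $\Gamma$ is
torsion-free. We identify effective 0-cycles on $\A^1$ with monic polynomials.
Then $\Pi_{\A^1} = \Z_p \times \Gamma$, and the reciprocity map is
\[
A \mapsto \big(\deg(A), \ T^{\deg(A)}A(1/T)\big).
\]
The inertia group at infinity is $\Gamma$. The {\sl level} of a character $\eta$
of $\Pi_{\A^1}$ is the least $N \ge 0$ such that $\eta$ kills $\Gamma_{N+1}$. If
$N \ge 1$, then $L(\A^1, \eta, s)$ is a polynomial of degree $N-1$ in $q^{-s}$. If
$N = 0$, it is not a polynomial.

The next lemma recovers addition from multiplication. It is an elementary
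relative of the arguments of Uchida \cite{Uch} and Tamagawa \cite{Tam}.

\begin{lem}\label{lem:line}
Let $\rho$ be a continuous endomorphism of $\Pi_{\A^1}$ which satisfies the
conditions of Lemma~\ref{lem:points}. Then $\rho$ is induced by an automorphism of
the ring $k[t]$, not necessarily $k$-linear.
\end{lem}
\begin{proof}
The map $\rho$ induces a multiplicative and degree preserving bijection $\lambda$
of the set of monic polynomials. The characters $\eta$ and $\eta \circ \rho$ have
the same $L$-function, hence the same level. It follows that
$\rho(\Gamma_j) \subset \Gamma_j$. Let $\tau_j$ be the induced additive endomorphism
of $\Gamma_j/\Gamma_{j+1} = k$.

Let $A$ be monic of degree $n \ge 1$ and let $x \in k$. The class of $(A + x)/A$ is
$1 + xT^n$ modulo $\Gamma_{n+1}$. Since $\lambda(A + x)$ and $\lambda(A)$ are monic of
degree $n$, we get
\begin{equation}\label{eqn:add}
\lambda(A + x) = \lambda(A) + \tau_n(x).
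\end{equation}
In particular, $\tau_n$ is bijective.

Write $\lambda(t) = t - \beta$. Since $t$ divides $A - A(0)$, we deduce from
\eqref{eqn:add} that $\lambda(A)(\beta) = \tau_n(A(0))$. The multiplicativity of
$\lambda$ then gives $\tau_{n+m}(xy) = \tau_n(x)\tau_m(y)$ for all $x, y \in k$. Setting
$u = \tau_1(1)$, we conclude that $\tau = u^{-1}\tau_1$ is an automorphism of the field
$k$ and that $\tau_n = u^n\tau$.

Now define $\lambda_0(A) = u^{\deg(A)}A^\tau((t - \beta)/u)$. This map is induced by a
ring automorphism of $k[t]$. It is multiplicative, satisfies \eqref{eqn:add} and
agrees with $\lambda$ on $t$. Every non-constant monic polynomial has the form
$tA + x$ with $A$ monic. So $\lambda = \lambda_0$ by induction on the degree. The lemma
follows from the density of the 0-cycles in $\Pi_{\A^1}$.
\end{proof}

\subsection{Comparison of character sums}

\begin{lem}\label{lem:fibration}
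Let $V$ be an integral $k$-scheme of finite type and dimension $d$. Let
$\pi: V \to B$ be a morphism to a smooth geometrically connected curve, with
geometrically irreducible generic fiber. Then
\[
S_n(V, \pi^*\eta) = q^{n(d-1)}\big(S_n(B, \eta) + O_\eta(1)\big)
\]
for every character $\eta$ of finite order of $\pi_1(B)$ whose restriction to
$\pi_1(B_{\ov{k}})$ lies outside a certain finite set.
\end{lem}
\begin{proof}
We may shrink $B$. So we can assume that the sheaves $R^j = R^j\pi_!\ov{\Q}_\ell$ are
lisse, that $R^{2d-2} = \ov{\Q}_\ell(1-d)$ and that $R^j = 0$ for $j > 2d-2$. The sheaf
$R^{2d-2}$ gives the main term. Let $\sL_\eta$ be the sheaf of rank one with trace
function $\eta$. The weights of $H^i_c(B, R^j \otimes \sL_\eta)$ are at most $i + j$.
For $j < 2d-2$, they can exceed $2d-2$ only if $(i,j) = (2, 2d-3)$. This group is
zero unless $\sL^{-1}_\eta$ is a geometric constituent of $R^{2d-3}$.
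\end{proof}

We say that $g' \in \sO(X)$ {\sl matches} $g \in \sO(Y)$ if $g'(x)$ and $g(\psi(x))$
have the same minimal polynomial over $\F_p$ for every $x \in |X|$.

\begin{prop}\label{prop:match}
Every primitive function $f \in \sO(Y)$ has a match in $\sO(X)$.
\end{prop}
\begin{proof}
Let $\pi$ and $\rho$ be as in Proposition~\ref{prop:pencil}. Since $\psi$ preserves
degrees, the first component of $\rho: \Pi_B \to \Z_p \times \Gamma$ is the degree
map. Let $\rho_\Gamma$ be the second component. Let $\ov{B}$ be the smooth
compactification of $B$, and let $U \subset \ov{B}$ be the largest open subset on
which $\rho$ is unramified.

We regard a character $\eta$ of $\Gamma$ as a character of $\Pi_{\A^1}$, and we set
$\eta' = \eta \circ \rho_\Gamma$. Then $\pi^*\eta' = \theta(f^*\eta)$ on $X^\circ$. If
$\eta \neq 1$, then $f^*\eta$ is geometrically non-trivial, so that
$S_n(Y, f^*\eta) = o(q^{nd})$. It follows that $\eta'$ is geometrically non-trivial.
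Thus distinct characters $\eta$ give geometrically distinct characters $\eta'$.

Let $S_n(\ov{B}, \eta')$ be the sum of the Frobenius values of $\eta'$ over those
points of $\ov{B}(k_n)$ at which it is unramified. We apply
Lemma~\ref{lem:fibration} to $\pi$ and to $f$. For all but finitely many $\eta$, we
find that $S_n(\ov{B}, \eta') - S_n(\A^1, \eta)$ is bounded as $n$ grows. By Weil's
theorem, when $\eta \neq 1$ this difference is an integral linear combination of
$n$-th powers of numbers of absolute value $q^{1/2}$. Therefore
\begin{equation}\label{eqn:sums}
S_n(\ov{B}, \eta') = S_n(\A^1, \eta)
\quad \mbox{for all $n$ and all but finitely many $\eta$.}
\end{equation}

Fix $n$. For $b \in \ov{B}(k_n)$, the images under $\rho_\Gamma$ of the Frobenius
elements at $b$ form a coset of the image of the inertia group. Let $\nu_b$ be the
invariant probability measure on this coset. The left side of \eqref{eqn:sums} is
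the Fourier transform of $\sum_b \nu_b$. The right side is the Fourier transform of
the projection of $\mu^{\A^1}_n$ to $\Gamma$. The difference of these two measures
has only finitely many non-zero Fourier coefficients. It is thus a continuous
multiple of the Haar measure of $\Gamma$, and has no atoms.

If $b \in U(k_n)$, then $\nu_b$ is a Dirac measure. Otherwise, the image of the
inertia group is infinite because $\Gamma$ is torsion-free, and $\nu_b$ has no atoms.
Comparing atoms, we get
\[
\rho_*\mu^U_n = \mu^{\A^1}_n \quad \mbox{for all } n \ge 1.
\]
In particular, $|U(k_n)| = q^n$ for all $n$. Hence $\ov{B}$ has genus zero and
$\ov{B} \setminus U$ is one rational point, so $U \simeq \A^1$. By
Lemma~\ref{lem:line}, the map $\rho$ is induced by an isomorphism of schemes
$U \to \A^1$. Composing it with $\pi$, we get a dominant morphism
$\pi': X^\circ \to \A^1$ with $\pi'_* = f_* \circ \gamma$.

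We claim that $f' = \pi'^*(t)$ is regular on $X$. If not, it has a pole of some
order $e$ along a prime divisor of the normal scheme $X$. The inertia group of this
divisor then maps onto a subgroup of index at most $e$ in the inertia group at
infinity. So its image in $\Gamma$ is infinite. This is impossible, since
$f_* \circ \gamma$ is defined on $\Pi_X$.

Thus $\pi'$ extends to $X$. By Lemma~\ref{lem:indep}, the cycles $\pi'_*[x]$ and
$f_*[\psi(x)]$ on $\A^1$ are equal for all $x \in |X|$. Projecting to $\A^1_{\F_p}$,
we see that $f'$ matches $f$.
\end{proof}

\section{Proofs of the main results}\label{sec:final}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}
\label{sec:proof-main}
Primitive functions have matches by Proposition~\ref{prop:match}, and each
constant matches itself. We note two consequences of Lemma~\ref{lem:rigid}.
\begin{enumerate}
\item[(a)] Two matches of the same function differ by a power of $F$ in
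$\sO(X_\pf)$.
\item[(b)] Matches $g'_1, g'_2$ of algebraically independent functions $g_1, g_2$
are algebraically independent.
\end{enumerate}
Statement (a) is the last assertion of that lemma. For (b), suppose that
$(g'_1, g'_2)$ maps $X$ into a curve $V \subset \A^2_{\F_p}$. Then the hypothesis of
the lemma holds for $Y$, the functions $g_1, g_2$ and $V$. Its conclusion is an
algebraic relation between $g_1$ and $g_2$.

Let $S$ be a finite set of primitive or constant functions which generates the
ring $\sO(Y)$. Choose a match $g'$ for each $g \in S$. Let $\Sigma(S)$ be the set of
ring homomorphisms $\sO(Y) \to \sO(X_\pf)$ which take each $g \in S$ to
$(g')^{p^e}$ for some $e \in \Z$ depending on $g$. By (a), this set does not depend
on the choices. It is non-empty, by Lemma~\ref{lem:rigid} applied to the functions
$g'$ and to the closed subscheme $Y \subset \A^S_{\F_p}$. The group $F^{\Z}$ acts on
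it.

We claim that $\Sigma(S)/F^{\Z}$ is finite for a suitable $S$. By
Lemma~\ref{lem:Bertini}, there are primitive functions $f_1, \dots, f_m$ which
generate $\sO(Y)$ over $k$. Each field $k(f_i)$ contains only finitely many
primitive functions, since these are generators of it. The same lemma therefore
gives a primitive $w \notin \bigcup_i k(f_i)$ such that all $w + f_i$ are primitive.
Note that $w$ and $f_i$ are algebraically independent. Take
\[
S = k \cup \{w\} \cup \{f_i, \ w + f_i \mid 1 \le i \le m\}.
\]
Let $h_1, h_2 \in \Sigma(S)$. After composing $h_2$ with a power of $F$, we can assume
that $h_1(w) = h_2(w)$. Set $u = h_1(w)$ and $v = h_1(f_i)$. There are integers $r$ and
$e$ with $h_2(f_i) = v^{p^r}$ and $h_2(w + f_i) = (u + v)^{p^e}$. Hence
\[
u + v^{p^r} = u^{p^e} + v^{p^e}.
\]
Since $u$ and $v$ are algebraically independent by (b), we get $r = e = 0$. So
$h_1$ and $h_2$ agree on all $f_i$. There are only finitely many possibilities for
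their restrictions to $k$, and the claim follows.

The non-empty sets $\Sigma(S)/F^{\Z}$ decrease as $S$ grows, and they are eventually
finite. So there is one homomorphism $h$ which lies in every $\Sigma(S)$. After
composing it with a power of $F$, we can assume that $h(\sO(Y)) \subset \sO(X)$. Let
$\phi: X \to Y$ be the corresponding morphism.

For every primitive $f$, the function $h(f)$ matches $f$. Since $k(x)$ and
$k(\psi(x))$ have the same order, this gives
$\chi_f(\phi_*[x]) = \chi_f([\psi(x)])$ for all $x \in |X|$. By
Lemma~\ref{lem:Bertini}, the same equality holds for every $f \in \sO(Y)$.
Lemma~\ref{lem:indep} now shows that $\phi_*[x] \equiv [\psi(x)]$ modulo $p$. Hence
$\phi(x) = \psi(x)$, and comparing degrees gives $\phi_*[x] = [\psi(x)]$. By density,
$\phi_* = \gamma$, that is, $\phi^* = \theta$.

The same argument applied to $\theta^{-1}$ gives a morphism $\phi': Y \to X$ which
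induces $\psi^{-1}$. By Lemma~\ref{lem:rigid}, both $\phi' \circ \phi$ and
$\phi \circ \phi'$ become powers of $F$ after perfection. So $\phi$ induces an
isomorphism $X_\pf \to Y_\pf$.

Finally, two isomorphisms which induce $\theta$ agree on closed points by
Lemma~\ref{lem:indep}. After composition with a power of $F$, both come from
morphisms $X \to Y$. They differ by a power of $F$ by Lemma~\ref{lem:rigid}. \qed

\vskip .3cm

{\sl Proof of Corollary~\ref{cor:cycles}:}
An isomorphism $\pi^{\rm ab}_1(X) \simeq \pi^{\rm ab}_1(Y)$ which extends $\psi$ induces
an isomorphism $\Pi_X \simeq \Pi_Y$ which extends $\psi$. By Lemma~\ref{lem:points} and
Theorem~\ref{thm:main}, the latter comes from an isomorphism $X_\pf \simeq Y_\pf$. This
isomorphism induces $\psi$ by Lemma~\ref{lem:indep}. The converse follows from the
topological invariance of the {\'e}tale site. \qed

\subsection{Proof of Theorem~\ref{thm:anab}}
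The groups $\pi_1(X)$ and $\pi_1(Y)$ have the same image in $\Gal(\ov{\F}_p/\F_p)$. So
$X$ and $Y$ have the same constant field $k$, of order $q$, and $\gamma$ identifies
their geometric fundamental groups. Let $\theta: \Pi^\vee_Y \to \Pi^\vee_X$ be induced
by $\gamma$.

By \cite[Theorem~1.1]{Ach}, the {\'e}tale cohomology of a connected affine
$\F_p$-scheme with coefficients in a locally constant constructible sheaf is the
cohomology of its fundamental group. Passing to the limit, we see that $\gamma$
induces Frobenius equivariant isomorphisms
\[
H^i(Y, \sL^{-1}_\chi) \simeq H^i(X, \sL^{-1}_{\theta(\chi)}).
\]
Since $X$ and $Y$ are smooth, Poincar{\'e} duality and the trace formula give
\[
q^{-n\dim(X)}S_n(X, \theta(\chi)) = q^{-n\dim(Y)}S_n(Y, \chi)
\]
for all $n$ and $\chi$. Hence $q^{-n\dim(X)}\gamma_*\mu^X_n = q^{-n\dim(Y)}\mu^Y_n$. By
Lemma~\ref{lem:indep}, every atom of $\mu^X_n$ or $\mu^Y_n$ has mass between $1$ and
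$n$. Letting $n$ grow, we get $\dim(X) = \dim(Y)$. Thus $\theta$ preserves
$L$-functions, and Theorem~\ref{thm:main} gives an isomorphism
$\phi: X_\pf \to Y_\pf$. It also gives the asserted uniqueness.

It remains to show that $\phi$ induces $\gamma$. Let $N \subset \pi_1(X)$ be an open
normal subgroup with quotient $G$. Let $X_N \to X$ and $Y_N \to Y$ be the $G$-covers
defined by $N$ and $\gamma(N)$. The preceding argument applies to $\gamma|_N$, and
gives an isomorphism $\phi_N: X_{N,\pf} \to Y_{N,\pf}$.

For $g \in G$, the maps $g^{-1}\phi_Ng$ and $\phi_N$ induce the same isomorphism
$\Pi_{X_N} \to \Pi_{Y_N}$. So $g^{-1}\phi_Ng = F^{e(g)}\phi_N$ for a unique integer
$e(g)$. The map $e: G \to \Z$ is a homomorphism, hence zero. Thus $\phi_N$ is
$G$-equivariant and descends to an isomorphism $\ov{\phi}_N: X_\pf \to Y_\pf$. The
map which $\ov{\phi}_N$ induces on fundamental groups agrees with $\gamma$ modulo
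$\gamma(N)$, up to conjugation.

Let $x \in |X|$ and choose a point of $X_N$ above it, of relative degree $m$. Pushing
its Frobenius element forward to $\Pi_Y$ in two ways gives
$m[\ov{\phi}_N(x)] = m[\phi(x)]$. By Lemmas~\ref{lem:indep} and~\ref{lem:rigid}, the maps
$\ov{\phi}_N$ and $\phi$ differ by a power of $F$. Since $F$ induces an inner
automorphism of the fundamental group, $\phi_*$ and $\gamma$ are conjugate modulo
$\gamma(N)$ for every $N$. They are therefore conjugate, by the compactness of
$\pi_1(Y)$. \qed

\end{document}
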